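# Optimal Matching Trees in High Dimensions and the Stability of Multivariate Ranks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the optimal quadratic matching between $N$ random points and a regular grid on the $d$-dimensional torus responds when one point is resampled. For every $d\ge5$, the number of points that change partner, divided by $\beta_d\sqrt N$, converges to the Rayleigh law, where $\beta_d\in(0,\infty)$ is a constant. Equivalently, this is the number of optimal transport ranks that change when one observation is replaced. More generally, the tree formed by all the alternating paths converges to the Brownian continuum random tree in the sense of finite-dimensional distributions. This establishes, for the grid model on the torus in dimensions $d\geq5$, the uniform spanning tree behaviour predicted by Caracciolo, Sicuro and Sportiello. The proof represents the tree exactly as a weighted spanning tree of a power diagram, and then analyses the random walk on that diagram.

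## 1 Introduction

Let $\mathbb T=(\mathbb R/L\mathbb Z)^d$, let $V=(\mathbb Z/L\mathbb Z)^d$ be the grid of *sites*, and put $N=L^d$. Draw $X_1,\dots,X_N$ independently and uniformly from $\mathbb T$. Match them bijectively to the sites so that the sum of squared distances is minimal. We consider two questions about this matching.

**(I) Stability of multivariate ranks.** The site matched to $X_i$ is its optimal transport rank, the basis of the distribution-free tests in [7, 11]. How many ranks change when one observation is replaced by an independent copy? For ordinary ranks on the line the mean is about $N/3$. In higher dimensions the changes follow a single alternating path, which depends on the whole sample.

**(II) Shape of the matching tree.** Match $N-1$ points optimally to the sites other than $v$, and let $v$ vary. Caracciolo, Sicuro and Sportiello [6] proved that each point uses exactly two sites, and that these pairs form a spanning tree. What does this tree look like for large $N$?

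Responses of optimal matchings to local perturbations have been studied numerically as excitations of a disordered ground state [5, 12]. For two independent samples in a Euclidean domain, it is conjectured in [6] that the tree in (II) behaves asymptotically like a uniform spanning tree, with detailed predictions in the plane.

For the uniform spanning tree of the discrete torus with $d\ge5$, the scaling limit is Aldous's continuum random tree (CRT) [1]. This was proved by Peres and Revelle [20], and in a stronger topology by Archer, Nachmias and Shalev [2]. Both works assume transitivity. With i.i.d. edge weights, Makowiec, Salvi and Sun [17] obtained the diameter up to a factor $N^{o(1)}$. We know of no earlier scaling limit for the matching tree in these dimensions.

We answer both questions for all $d\ge5$. The main steps are as follows.

**(i) An exact description.** Given the dual potentials, the matching tree is a weighted spanning tree of a power diagram with Dirichlet cell volumes (Theorem 2.1). The diagram itself appears in Ndiaye's work on conformal prediction [19]. A related change of variables, with a matrix-tree factor, is used by Mordant [18] for i.i.d. costs.

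**(ii) Control of the diagram.** Its conductances are dependent, unbounded and not bounded away from zero. We prove an eigenvalue bound and a law of large numbers for this network (Propositions 2.3 and 2.4), using the regularity theory of Goldman, Huesmann and Otto [10].

**(iii) The scaling limit.** We obtain the limit law with a deterministic constant (Theorem 3.1). The comparison with the complete graph follows the scheme of [20], with spatial averages taking the place of transitivity.

Section 2 describes the tree and the network. Section 3 states the limit theorem, and Section 4 discusses its scope. The proofs are in Appendix A, and the results that we quote are in Appendix B.

## 2 The matching tree

### 2.1 Preliminaries: Power diagrams

Constants in $\lesssim$ depend only on $d$ and on any exponents that have been fixed. Limits are taken as $L\to\infty$.

Extend $c\in\mathbb R^V$ periodically to $\mathbb Z^d$, and set
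$$u(x)=\min_{v\in\mathbb Z^d}\big\{\tfrac12|x-v|^2+c_v\big\}.$$
The *cell* $C_v$ is the convex polytope on which $v$ attains the minimum, and $m_v$ is its volume. The map $T$ that sends $C_v$ to $v$ is the gradient of the convex function $\frac12|x|^2-u$. It transports Lebesgue measure optimally to $\sum_vm_v\delta_v$ on $\mathbb T$. Each coordinate of $T(x)-x$ is at most $L/2$ in absolute value.

For distinct $v,w\in V$ define
$$a_{vw}=\sum_{w'\equiv w \bmod L}\frac{\mathcal H^{d-1}(C_v\cap C_{w'})}{|v-w'|},\qquad \pi_v=\sum_{w\neq v}a_{vw},\qquad \bar\pi_v=\frac{\pi_v}{\pi(V)}.$$
Let $\mathcal L$ be the Laplacian of this network and $\mathcal E(f)=\sum_{\{v,w\}}a_{vw}(f_v-f_w)^2$ its energy. The *walk* is the lazy Markov chain with $P(v,v)=\frac12$ and $P(v,w)=a_{vw}/(2\pi_v)$. Its stationary law is $\bar\pi$. We write $\mathrm{LE}$ for chronological loop erasure.

Let $\Omega$ be the set of $c$, modulo constants, for which all $m_v$ are positive. We use a standard fact of semi-discrete transport [4, 14]:
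$$c\mapsto m\ \text{ is a $C^1$ diffeomorphism of $\Omega$ onto }\ \Sigma=\Big\{m>0:\sum_vm_v=N\Big\},\ \text{ with derivative }-\mathcal L. \tag{2.1}$$

### 2.2 The law of the tree

Let $M_v$ be the optimal matching of $X_1,\dots,X_{N-1}$ onto $V\setminus\{v\}$ for the cost $\frac12\mathrm{dist}^2$. Let $c_v$ be its total cost. From now on, the cells and the network are those of this random vector $c$.

Let $Y_1,\dots,Y_k$ be further independent uniform points. Denote by $R^{(j)}_i$ the rank of $X_i$ in the sample $(X_1,\dots,X_{N-1},Y_j)$, and put
$$H_{jl}=\#\{i\le N-1:\ R^{(j)}_i\ne R^{(l)}_i\}.$$
Thus $H_{12}$ is the quantity in problem (I). The following result is proved in Appendix A.1.

**Theorem 2.1.** *Let $d\ge2$.*

*(a) The vector $m$ is uniformly distributed on $\Sigma$.*

*(b) Almost surely each $X_i$, $i\le N-1$, lies in exactly two cells, and the pairs of their sites form a spanning tree $\mathcal T$ of $V$. The matching $M_v$ sends each point to the endpoint of its edge that is farther from $v$ in $\mathcal T$.*

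*(c) Given the cells, the probability of any spanning tree is proportional to the product of its conductances $a_{vw}$.*

*(d) $H_{jl}=d_{\mathcal T}(U_j,U_l)$, where $U_j$ is the site whose cell contains $Y_j$ and $d_{\mathcal T}$ is the graph distance in $\mathcal T$.*

**Remark 2.1** (Other sites). The proof does not use the lattice structure. It applies to any $N$ distinct sites, and hence, by conditioning, to a second random sample. The tree in (b) is the one constructed in [6].

### 2.3 Properties of the network

From here on $d\ge5$. For $z\in\mathbb Z^d$, let $\varrho_z$ be the smallest integer $\varrho\geq4$ with the following property: for every $r\ge\varrho$ there is $h\in\mathbb R^d$ such that
$$|x-v-h|\le\frac r{10d}\quad\text{whenever } x\in C_v \text{ and either } |v-z|<r \text{ or } |x-z-h|<r. \tag{2.2}$$
Taking $h=0$ shows that $\varrho_z\lesssim L$. Taking $z=v$ and $r=\varrho_v$ gives
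$$\operatorname{diam}C_v\le\varrho_v,\qquad |w-v|\le\varrho_v\ \text{ if }\ \operatorname{dist}(C_w,C_v)\le2. \tag{2.3}$$
In particular $\pi_v\le\mathcal H^{d-1}(\partial C_v)\lesssim\varrho_v^{d-1}$.

The next three propositions are proved in Appendices A.2–A.4.

**Proposition 2.2** (Regularity). *For every $p<\infty$ we have $\mathbb E\varrho_z^p\lesssim1$. Also $\mathbb E\int_{[0,1]^d}|T(x)-x|^2dx\lesssim1$.*

**Proposition 2.3** (Eigenvalues). *Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{N-1}$ be the eigenvalues of $\mathcal E$ in $\ell^2(\pi)$ or in $\ell^2(m)$. In both cases*
$$\mathbb E\,\#\{j:\lambda_j\le\lambda\}\lesssim1+N\lambda^{9/4}\qquad(\lambda>0).$$
*In $\ell^2(m)$ we always have $\lambda_1\gtrsim L^{-2}$. In $\ell^2(\pi)$, for each $\eta>0$, we have $\lambda_1\ge L^{-2-\eta}$ with probability tending to one.*

**Proposition 2.4** (Spatial averages). *Fix $r$ and $p\in\{1,2\}$. Let $A$ be an event determined by the coincidences among the positions, up to time $r$, of three independent walks started at the same site. Then $N^{-1}\sum_v\pi_v^p\,\mathbf P_v(A)$ converges in probability to a constant. In particular $\pi(V)/N$ converges to a constant, and this constant is positive.*

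## 3 The scaling limit

Let $(D_{jl})_{j,l\le k}$ be the distances between $k$ independent random points of the CRT. We normalize the CRT as the limit of the uniform tree on $n$ labelled vertices with edges of length $n^{-1/2}$. Our main result is proved in Appendix A.6.

**Theorem 3.1.** *For every $d\ge5$ there is $\beta_d\in(0,\infty)$ such that, for every $k\ge2$,*
$$\Big(\frac{H_{jl}}{\beta_d\sqrt N}\Big)_{j,l\le k}\ \overset{w}{\longrightarrow}\ (D_{jl})_{j,l\le k}.$$
*In particular,*
$$\mathbb P\big(H_{12}>x\beta_d\sqrt N\big)\longrightarrow e^{-x^2/2}\qquad(x\ge0).$$

**Remark 3.1** (Convergence of the tree). By Theorem 2.1(d), the theorem says that $(V,\ d_{\mathcal T}/(\beta_d\sqrt N),\ m/N)$ converges to the CRT in the Gromov-weak sense. Up to the scale factor, this is the limit found in [20] for the uniform spanning tree of the same torus.

**Remark 3.2** (Dynamic matching). Any algorithm that maintains the exact optimal matching must typically reassign order $\sqrt N$ points per replacement, even on uniformly random input.

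To describe the constant, we fix three time scales, rounded to integers:
$$\theta=L^{2.1},\qquad \ell=L^{2.2},\qquad b=L^{2.3}.$$
Given the network, let $S$ and $S'$ be independent stationary walks of $b'=b-2\ell$ steps. Writing $\mathbf P$ and $\mathbf E$ for probability and expectation given the network, set
$$\kappa_N=\frac{\mathbf E|\mathrm{LE}(S)|}{b},\qquad p_N=\mathbf P\big(S'\cap \mathrm{LE}(S)\ne\emptyset\big),\qquad\chi_N=\frac{Np_N}{b^2}.$$

**Proposition 3.2.** *There are constants $\kappa,\chi\in(0,\infty)$ such that $\kappa_N\to\kappa$ and $\chi_N\to\chi$ in probability.*

This is proved in Appendix A.5. The constant in Theorem 3.1 is $\beta_d=\kappa/\sqrt\chi$.

## 4 Discussion

We have found the limit law in problem (I) and the limiting tree in problem (II) for uniform points matched to a grid on the torus, in every dimension $d\ge5$. The restriction on $d$ enters twice: the eigenvalue exponent must exceed $2$, and the mixing time, about $L^2$, must be much smaller than $\sqrt N$. In dimension four we expect the same limit with a logarithmic correction, as for the uniform spanning tree [22].

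The conjecture in [6] concerns two random samples in a domain with boundary. Theorem 2.1 covers two samples, but our proof of Theorem 3.1 uses the separation of the sites and the absence of a boundary. We do not prove that version, nor convergence in the Gromov–Hausdorff sense.

## A Proofs

### A.1 Proof of Theorem 2.1

Take any $c\in\Omega$, normalized by $c_0=0$, and any spanning tree with an ordering $e_1,\dots,e_{N-1}$ of its edges. Choose points $x_i$ that lie in exactly two cells, whose sites are the endpoints of $e_i$.

Every bijection of these points onto $V\setminus\{v\}$ has cost at least $\sum_iu(x_i)-\sum_{w\ne v}c_w$. Equality holds exactly when each $x_i$ goes to an endpoint of $e_i$. A tree admits exactly one such bijection, the one described in (b). So the optimal cost equals $c_v$ plus a constant independent of $v$. In particular, the points determine $c$ and the ordered tree.

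We compute the measure of these configurations. Suppose $x_i$ lies on the facet between lifted sites $v_i$ and $w_i$. Then
$$\tfrac12|x_i-v_i|^2-\tfrac12|x_i-w_i|^2=c_{w_i}-c_{v_i}.$$
The left side is affine in $x_i$, with gradient of length $|v_i-w_i|$. The linear map from $c$ to its differences along a spanning tree has determinant $\pm1$. By the coarea formula, the configurations with a given unordered tree $\tau$ and with potential in $dc$ have probability
$$\frac{(N-1)!}{N^{N-1}}\prod_{e\in\tau}a_e(c)\,dc. \tag{A.1}$$

By the matrix-tree theorem, the sum over $\tau$ of the products is the determinant of $\mathcal L$ with the row and column of $0$ removed. By (2.1), this is the Jacobian of $c\mapsto(m_v)_{v\ne0}$. The image of that map has volume $N^{N-1}/(N-1)!$. Hence (A.1) has total mass one, and almost every sample arises in this way. This proves (a), (b) and (c).

The optimal matching of $(X_1,\dots,X_{N-1},Y_j)$ sends $Y_j$ to the site minimizing $\frac12\mathrm{dist}(Y_j,v)^2+c_v$, which is $U_j$. It agrees with $M_{U_j}$ on the other points. By (b), $M_v$ and $M_w$ differ exactly on the edges of the tree path from $v$ to $w$. This proves (d). ∎

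### A.2 Proof of Proposition 2.2

The argument is the construction of a regularity radius in [9], applied to exponential weights. Fix $p$. Since $\varrho_z\lesssim L$, we may assume that $L$ is large. By Theorem 2.1(a) we may write $m_v=NE_v/\sum_{w\in V}E_w$ with i.i.d. standard exponentials $E_v$. Put $\mu=\sum_{v\in\mathbb Z^d}m_v\delta_v$, and let $W_R$ be as in Lemma B.1. We claim that
$$\mathbb E\big(R^{-d}W_R^2\big)^p\lesssim1\qquad\text{for } R_0(p)\le R\lesssim L. \tag{A.2}$$

The factor $N/\sum_wE_w$ has bounded moments of every fixed order, so we may replace $m_v$ by $E_v$. Partition $B_R$ into the Voronoi regions $A_v$ of its lattice points. Their diameters are bounded above and their volumes below. Spread each atom uniformly over its region, at a squared cost $\lesssim\sum_vE_v$, and call the resulting density $f$.

Let $\bar f$ be the mean of $f$. By [21], the squared distance from $f$ to $\bar f$ is at most $4\bar f^{-1}\|f-\bar f\|_{\dot H^{-1}}^2$. The factor $\bar f^{-1}$ has bounded moments of any fixed order once $R$ is large. We split $f$ into two parts.

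- The function $\mathbb Ef-1$ is bounded and vanishes outside a boundary layer of bounded width. By the trace inequality, its squared $\dot H^{-1}$ norm, after centring, is $\lesssim R^d$.
- The function $f-\mathbb Ef$ equals $\sum_v(E_v-1)\mathbf 1_{A_v}/|A_v|$. Each centred $\mathbf 1_{A_v}/|A_v|$ has bounded $\dot H^{-1}$ norm, by the Sobolev–Poincaré inequality. The sum splits into boundedly many sums of independent terms. The Marcinkiewicz–Zygmund inequality in Hilbert space bounds the $2p$-th moment of its norm by a multiple of $R^{dp}$.

Hölder's inequality now gives (A.2). The same argument on the torus gives
$$\mathbb E\Big(N^{-1}\int_{\mathbb T}|T(x)-x|^2dx\Big)^p\lesssim1. \tag{A.3}$$
By translation invariance, this contains the second assertion of the proposition.

Apply Lemma B.1 to the coupling $(T,\mathrm{id})_\#dx$, with $\bar R$ a large multiple of $L$. By (A.2), (A.3) and Markov's inequality, its hypotheses hold for a given $\underline R\geq R_0(p)$ except with probability
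$$\lesssim\sum_{R=2^{-j}\bar R\ge\underline R}\big(\underline R^{3/2}R^{1/2}\big)^{-p}\lesssim\underline R^{-2p}.$$
When they hold, the lemma gives (2.2) at $z=0$ for $C\underline R\le r\le\bar R/C$. For larger $r$ we can take $h=0$. Hence $\mathbb P(\varrho_0>C\underline R)\lesssim\underline R^{-2p}$. ∎

### A.3 Proof of Proposition 2.3

We prove a local Poincaré inequality by integrating along lines, as in the theory of finite volume schemes [8].

Let $Q$ be a box of sites with sides in $[r,2r]$, and suppose that $\varrho_v\le s\le r$ for all $v\in Q$. Apply (2.2) at a site of $Q$ with radius $4dr$. It yields a cube $K$ of side comparable to $r$ that contains all cells of $Q$. Moreover, every cell meeting $K$ has its site within distance $Cr$ of $Q$.

View $f\in\mathbb R^V$ as a periodic function that is constant on cells. Let $f_K$ be its mean over $K$, and set
$$\mathcal E_K(f)=\sum_{\{v,w\}\subset\mathbb Z^d}\frac{\mathcal H^{d-1}(C_v\cap C_w\cap K)}{|v-w|}(f_v-f_w)^2.$$

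Consider a generic segment crossing $K$ in the $i$-th coordinate direction. Whenever it passes from $C_v$ to $C_w$ we have $w_i-v_i>0$. These increments add up to $O(r)$. By Cauchy–Schwarz, the oscillation of $f$ on the segment satisfies
$$(\operatorname{osc}f)^2\lesssim r\sum_{\text{crossings}}\frac{(f_w-f_v)^2}{w_i-v_i}.$$
The segments crossing a given facet have measure equal to its area in $K$ times $(w_i-v_i)/|w-v|$. Integrating over segments gives $\int(\operatorname{osc}f)^2\lesssim r\,\mathcal E_K(f)$. The Efron–Stein inequality on the cube then yields
$$\int_K(f-f_K)^2\lesssim r^2\mathcal E_K(f),\qquad\text{and hence}\qquad\int_{\text{segments}}\sup(f-f_K)^2\lesssim r\,\mathcal E_K(f). \tag{A.4}$$

The weight $\pi_v$ is at most the surface area of $C_v$. This is at most twice the sum of the areas of its $d$ coordinate projections. By (2.3), each segment meets $O(rs^d)$ cells of $Q$. Therefore (A.4) implies
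$$\sum_{v\in Q}(\pi_v+m_v)(f_v-f_K)^2\lesssim s^dr^2\,\mathcal E_K(f). \tag{A.5}$$

For $r\le L$, partition $V$ into such boxes and take $s=r^\eta$. Call a box *bad* if some $\varrho_v$ in it exceeds $s$. By Proposition 2.2, this has probability $\lesssim r^{-d}$.

Impose the condition $f=0$ on bad boxes and $f_K=0$ on the others. The expected number of these linear conditions is $\lesssim Nr^{-d}$. Each facet contributes to boundedly many of the $\mathcal E_K$. So, on the resulting subspace, (A.5) gives
$$\sum_v(\pi_v+m_v)f_v^2\lesssim r^{2+d\eta}\mathcal E(f).$$
By the min–max principle, the expected number of eigenvalues below a small multiple of $r^{-2-d\eta}$ is $\lesssim Nr^{-d}$. Choosing $\eta$ with $d/(2+d\eta)\ge9/4$ proves the counting bound.

The case $r=L$, with a single box and a smaller $\eta$, gives the gap in $\ell^2(\pi)$. For $K=[0,L]^d$, the increments along a segment always add up to $O(L)$. So (A.4) holds deterministically and gives the gap in $\ell^2(m)$. ∎

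### A.4 Proof of Proposition 2.4

We show that the diagrams have a unique local limit. The method is compactness followed by uniqueness, as used for empirical rank maps in [7]. For uniqueness of stationary optimal allocations, compare [13]. Write $\square=[0,1]^d$, and normalize $c$ by $\int_{\mathbb T}u=0$.

*Step 1: the potential is bounded in $L^2$.* Let $\Gamma(v,w)$ be the kernel, with respect to $m$, of the inverse of $m^{-1}\mathcal L$ on functions of $m$-mean zero. A perturbation $\delta m$ changes $u(x)$ by $\delta c_{T(x)}$. The normalization forces $\sum_vm_v\,\delta c_v=0$. Hence (2.1) gives
$$\delta u(x)=-\sum_w\Gamma(T(x),w)\,\delta m_w.$$

Tensorize the Poincaré inequality $\operatorname{Var}g(E)\le\mathbb E[E\,g'(E)^2]$ for an exponential variable, and use $m_v=NE_v/\sum_wE_w$. This gives $\operatorname{Var}u(x)\le2\,\mathbb E\sum_wm_w\Gamma(T(x),w)^2$. With the eigenvalues in $\ell^2(m)$, Proposition 2.3 yields
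$$\int_{\mathbb T}\operatorname{Var}u(x)\,dx\le2\,\mathbb E\sum_{j\ge1}\lambda_j^{-2}\lesssim L^4+N\lesssim N.$$
The function $\mathbb Eu$ is $\mathbb Z^d$-periodic and has mean zero. Its gradient is bounded in $L^2(\square)$, because $\nabla u(x)=x-T(x)$. Therefore $\mathbb E\int_\square(u^2+|\nabla u|^2)\lesssim1$.

*Step 2: subsequential limits.* Since $\frac12|x|^2-u$ is convex, the pair $(m,u)$ is tight for local uniform convergence. Let $(E,u)$ be a subsequential limit, realized almost surely. It is $\mathbb Z^d$-stationary, satisfies the bound of Step 1, and its weights $E_v$ are i.i.d. exponential.

The maps $T$ converge almost everywhere, so the limit $T$ takes values in $\mathbb Z^d$. Fatou's lemma gives $|C_v|\le E_v$, and stationarity gives $\mathbb E|C_v|=1$. Hence $|C_v|=E_v>0$. The limiting cells are thus bounded convex bodies. They form a locally finite power diagram, and the cells, potentials and facet areas all converge.

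*Step 3: uniqueness.* Take two subsequential limits, and couple them to be conditionally independent given $E$. Call their maps $T_1,T_2$, and let $u_1,c^1$ be the potentials of the first. For $i=1,2$, stationarity gives
$$\mathbb E\int_\square c^1_{T_i(x)}\,dx=\mathbb E[E_0c^1_0].$$
These quantities are integrable, because $c^1_{T_1(x)}=u_1(x)-\frac12|x-T_1(x)|^2$. It follows that
$$\mathbb E\int_\square\Big(\tfrac12|x-T_2(x)|^2+c^1_{T_2(x)}-u_1(x)\Big)dx=\tfrac12\,\mathbb E\int_\square\big(|x-T_2(x)|^2-|x-T_1(x)|^2\big)dx.$$
The integrand on the left is nonnegative. Exchanging the two limits shows that the right side is also nonpositive. So the integrand vanishes, and $T_1=T_2$ almost everywhere.

The limiting diagram is therefore unique and is an equivariant function of $E$. In particular, it is ergodic.

*Step 4: averaging.* The field $g_v=\pi_v^p\,\mathbf P_v(A)$ converges in distribution to a stationary ergodic field, whose mean we call $\bar g$. It is uniformly integrable by Proposition 2.2. By translation invariance, for each fixed box $Q$,
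$$\mathbb E\Big|\frac1N\sum_{v\in V}g_v-\bar g\Big|\le\mathbb E\Big|\frac1{|Q|}\sum_{v\in Q}g_v-\bar g\Big|.$$
Let $L\to\infty$, then let $Q$ grow and apply the ergodic theorem. The limit of $\pi(V)/N$ is positive because every limiting cell has a facet. ∎

### A.5 Proof of Proposition 3.2

We first collect estimates for the walk. Put
$$\Delta(r)=\sum_{r<t\le4b}(t+1)\sum_v\bar\pi_vP^t(v,v).$$
Let $S^1,S^2,S^3$ be independent walks from a common starting site of law $\bar\pi$, and let
$$g=\mathbf P\big(S^1[0,b]\cap S^2[1,b]=\emptyset\big).$$

**Lemma A.1.**

*(i) With probability tending to one, $|P^t(v,w)/\bar\pi_w-1|\le N^{-10}$ for all $v,w$ and all $t\ge\theta$. Moreover $2\bar\pi_w\le L^{0.05}/N$, and a walk started from $m/N$ is at $w$ with probability at most $L^{0.05}/N$ at every time.*

*(ii) For each $\delta>0$, $\lim_{r\to\infty}\limsup_L\mathbb P(\Delta(r)>\delta)=0$. Also $\sum_{t\le2b}(t+1)\operatorname{tr}P^t=O_{\mathbb P}(N)$.*

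*(iii) $1/g=O_{\mathbb P}(1)$.*

*Proof.* (i) For any $\eta>0$, with probability tending to one, all $\varrho_v$ are at most $L^\eta$ and all $m_v$ are at least $N^{-2}$. On this event, (2.3) gives $m_v\lesssim\varrho_v^2\pi_v$ and $\pi_v\lesssim\varrho_v^{d-1}$.

Hence $m/N\le CL^{2\eta}\bar\pi$, and this domination is preserved by the walk. This gives the pointwise bounds. The mixing bound follows from $|P^t(v,w)/\bar\pi_w-1|\le e^{-\lambda_1t/2}/\min\bar\pi$ and Proposition 2.3.

(ii) Proposition 2.3 gives $\mathbb E\operatorname{tr}P^t\lesssim1+Nt^{-9/4}$. This implies the second assertion, since $b^2\le N$. Next,
$$\sum_v\pi_vP^t(v,v)\le t^{1/8}\operatorname{tr}P^t+\sum_v\pi_v\mathbf 1\{\pi_v>t^{1/8}\}.$$
The last sum has mean $\lesssim Nt^{-4}$. Therefore
$$\mathbb E\big[\pi(V)\Delta(r)/N\big]\lesssim r^{-1/8}+b^{17/8}/N.$$
The last term tends to zero, and Proposition 2.4 controls $\pi(V)/N$.

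(iii) We use a last-intersection argument as in [15]. By reversibility,
$$\mathbf P(S^1_i=S^2_j=v)=\bar\pi_vP^{i+j}(v,v)\le\bar\pi_v.$$
Among the pairs $i,j\le2b$ with $S^1_i=S^2_j$, choose one with maximal $j$. Except with probability $\Delta(r)$, it has $i+j\le r$. In that case $S^1[i,i+b]$ and $S^2[j+1,j+b]$ are disjoint, provided $r\le b$. The Markov property gives $1\le(r+1)^2g+\Delta(r)$. Now apply (ii). ∎

*Convergence.* Let $A_s$ be the event that $S(s,b']$ avoids $\mathrm{LE}(S[0,s])$. Then $|\mathrm{LE}(S)|=\sum_s\mathbf 1_{A_s}$. On $A_s$, the path $\mathrm{LE}(S)$ is the union of $\mathrm{LE}(S[0,s])$ and $\mathrm{LE}(S[s,b'])$.

Reverse time before $s$ and use Lemma B.2(c). For $p_N$, also decompose according to the last time $t$ at which $S'$ is on $\mathrm{LE}(S)$. We obtain
$$\kappa_N=\frac1b\sum_{s\le b'}\mathbf P(B_s),\qquad\chi_N=\frac1{b^2}\sum_{s,t\le b'}\mathbf E\big[N\bar\pi_{S^1_0}\mathbf 1_{B_s\cap B'_{st}}\big],$$
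where
$$B_s=\big\{S^2[1,b'-s]\text{ avoids }\mathrm{LE}(S^1[0,s])\big\},$$
$$B'_{st}=\big\{S^3[1,b'-t]\text{ avoids }\mathrm{LE}(S^1[0,s])\cup\mathrm{LE}(S^2[0,b'-s])\big\}.$$

Except with probability $9\Delta(r)$, the following hold up to time $b$:

- two of the three walks meet only at times $i,j$ with $i+j\le r$;
- no walk revisits its range on $[0,r]$ after time $2r$, or its range on $[0,2r]$ after time $4r$.

By the second property, the set $\mathrm{LE}(S^i[0,s])\cap S^i[0,r]$ is the same for all $s\in[4r,b]$. Suppose that $s$, $b'-s$ and $b'-t$ are all at least $4r$. Then, outside the exceptional event, $B_s$ and $B'_{st}$ agree with their versions in which all three walks take $4r$ steps.

The weight $N\bar\pi_{S^1_0}$ has second moment $O_{\mathbb P}(1)$. So $\kappa_N$ and $\chi_N$ differ from their $4r$-step versions by at most $O_{\mathbb P}(1)\Delta(r)^{1/2}+o_{\mathbb P}(1)$. Those versions converge to constants by Proposition 2.4. By Lemma A.1(ii), these constants form Cauchy sequences in $r$. Hence $\kappa_N\to\kappa$ and $\chi_N\to\chi$, with finite limits.

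*Positivity.* Since $\mathbf P(A_s)\ge g$, Lemma A.1(iii) gives $\kappa>0$. Now let
$$Z=\sum_{s,t\le b'}\mathbf 1_{A_s}\,\mathbf 1\{S'_t=S_s\}/\bar\pi_{S_s}.$$
Then $\mathbf EZ=(b'+1)b\kappa_N$. Dropping the indicators $\mathbf 1_{A_s}$ and using reversibility,
$$\mathbf EZ^2\le\sum_{s,s',t,t'}\operatorname{tr}P^{|s-s'|+|t-t'|}=O_{\mathbb P}(b^2N).$$
Since $p_N\ge(\mathbf EZ)^2/\mathbf EZ^2$, we conclude that $\chi>0$. ∎

### A.6 Proof of Theorem 3.1

We condition on the network. The error terms below are understood in probability with respect to it. By Theorem 2.1, it suffices to study $d_{\mathcal T}(U_j,U_l)$, where $\mathcal T$ is the weighted spanning tree and the $U_j$ are independent with law $m/N$. Put $n=\lfloor1/p_N\rfloor$. By Proposition 3.2, $n$ is of order $N/b^2$, and
$$\kappa_Nb\sqrt n=(\beta_d+o(1))\sqrt N. \tag{A.6}$$

*Step 1: killing.* Fix $t\in(0,1)$, and define $q$ by $(1-q)^b=1-t/\sqrt n$. Add a vertex $\partial$, joined to each $v$ with conductance $2q\pi_v/(1-q)$. Let $F$ be the restriction to $V$ of the weighted spanning tree of this larger network.

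By Lemma B.2(b), we can couple $F\subset\mathcal T$. So the two distances agree for sites connected in $F$. We generate the relevant part of $F$ by Wilson's algorithm, using walks from $U_1,\dots,U_k$ that are killed with probability $q$ at each step.

Divide each walk into blocks of $b$ steps, and continue it to the end of its last block. The number of blocks in each walk is geometric with parameter $t/\sqrt n$. We condition on the lifetimes. The total number of blocks is $M=O(\sqrt n)=O(\sqrt N/b)$. Number the blocks consecutively through the $k$ walks.

Let $S^{(i)}$ be block $i$ with $\ell$ steps removed at each end. By Lemma A.1(i), up to $o(1)$ in total variation, the $S^{(i)}$ are independent stationary walks. For $i<j$ put
$$I_{ij}=\mathbf 1\{S^{(j)}\cap\mathrm{LE}(S^{(i)})\ne\emptyset\}.$$

*Step 2: a good event.* Call a time *marginal* if it is within $2\ell$ of an end of a block, or lies in one of the last two blocks of a walk. Call two times *far* if they belong to different walks or differ by more than $\theta$. Call $s$ a *cut time* if the ranges of its walk on $[s-\theta,s]$ and on $(s,s+\theta]$ are disjoint. We claim that the following hold with probability $1-o(1)$.

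(G1) Every window of $\ell$ consecutive times in a walk contains a cut time.

(G2) No site is visited at two far times, one of which is marginal.

(G3) Each $S^{(i)}$ meets at most one other $S^{(j)}$.

For (G1), test times that are $3\theta$ apart. By Lemma A.1(i), each is a cut time with conditional probability at least $g/2$, given the earlier tests. A window contains order $L^{0.1}$ tests, so a union bound applies.

For (G2), there are $O(\sqrt N)$ times, of which $O(\sqrt NL^{-0.1})$ are marginal. Each far pair gives a coincidence with probability at most $L^{0.05}/N$. So the failure probability is $O(L^{-0.05})$.

For (G3), a stationary block meets a given set of at most $b$ sites with probability at most $b^2L^{0.05}/N$. Since $d\geq5$, the failure probability is at most a constant times
$$M^3\big(b^2L^{0.05}/N\big)^2=O\big(L^{2.4-d/2}\big)=o(1). \tag{A.7}$$

*Step 3: reduction to blocks.* Work on the good event. Cut the walks at one cut time among the first $\ell$ times of each block. This gives one *piece* per block, with two exceptions: the first piece of a walk starts at time zero, and the last two blocks form a single piece that ends at the killing time. Two distinct pieces can meet only at far times. By (G2), both times are then non-marginal.

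Consider the piece of a block $i$ that is not among the last two of its walk. Choose two more cut times, at distance between $\ell$ and $2\ell$ from the two ends of the block. By (G2), they divide the piece into three disjoint parts, and they do the same for $S^{(i)}$. So the loop erasures of the piece and of $S^{(i)}$ share their central part. They differ only in $O(\ell)$ sites, all visited at marginal times.

Consequently, piece $j$ meets the loop erasure of an earlier piece $i$ if and only if $I_{ij}=1$. By (G3), each piece meets at most one other.

Now run Wilson's algorithm piece by piece. By induction, an earlier piece that has not yet met another piece is in one of two states. Either it is *present*, and contributes its whole loop erasure to the current forest or path, or it contributes nothing. When piece $j$ is run, there are three cases.

1. No present $i$ has $I_{ij}=1$. Then the loop erasure of piece $j$ is appended.
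2. Some present $i$ in the same walk has $I_{ij}=1$. Then the pieces between $i$ and $j$ are erased. At most $O(b)$ sites of pieces $i$ and $j$ remain, and no later piece meets them.
3. Some present $i$ in an earlier walk has $I_{ij}=1$. Then the walk stops and is attached to piece $i$.

Apply the same rules to the indices alone, identifying $j$ with $i$ in cases 2 and 3. This defines a forest $F^*$ of blocks, which depends only on the array $(I_{ij})$ and the numbers of blocks. Let $J=\sum_{i<j}I_{ij}$, which is $O(1)$ in probability.

Two starting sites are connected in $F$ exactly when their initial blocks are connected in $F^*$. In that case, their distance in $F$ is the sum of $|\mathrm{LE}(S^{(i)})|$ along the path in $F^*$, up to an error $O(M\ell+b(k+J))=o(\sqrt N)$.

The path in $F^*$ consists of $O(k+J)$ intervals of consecutive indices. The variables $|\mathrm{LE}(S^{(i)})|$ lie in $[0,b]$ and have mean $\kappa_Nb$. By Kolmogorov's maximal inequality, their sums over all intervals deviate from their means by $O(b\sqrt M)=o(\sqrt N)$. Hence
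$$d_F(U_j,U_l)=\kappa_Nb\,d_{F^*}(j,l)+o(\sqrt N), \tag{A.8}$$
where $d_{F^*}(j,l)$ is the distance between the initial blocks of walks $j$ and $l$.

*Step 4: comparison with the complete graph.* For independent blocks, $I_{ij}$ is independent of all the indicators that involve neither $i$ nor $j$. By (A.7) and Lemma B.3, the array $(I_{ij})$ is within $o(1)$ in total variation of an i.i.d. Bernoulli$(p_N)$ array.

The same is true of the array $\mathbf 1\{\xi_i=\xi_j\}$, where the $\xi_i$ are i.i.d. uniform on $\{1,\dots,n\}$. Indeed, $M^3/n^2$ and $M^2|p_N-1/n|$ both tend to zero.

With probability $1-o(1)$, no index of this second array occurs in two pairs. The three rules of Step 3 are then exactly Wilson's algorithm on the complete graph $K_n$, with killing probability $t/\sqrt n$ per step. Let $F_n$ be the resulting forest. We may couple $F^*$ with $F_n$ so that they agree with probability $1-o(1)$. By Lemma B.2(b), we may also take $F_n$ to lie inside a uniform spanning tree of $K_n$.

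*Step 5: removing the killing.* In $K_n$ with unit conductances, the conductance to $\partial$ is $\sigma\sim t\sqrt n$. Suppose the first loop-erased path has $i$ vertices so far. A walk from any other vertex reaches $\partial$ before this path with probability $\sigma/(\sigma+i)$. By Lemma B.2(d), the path therefore steps to $\partial$ next with probability
$$\frac{\sigma}{\sigma+(n-i)\sigma/(\sigma+i)}=\frac{\sigma+i}{\sigma+n}.$$
So it has at most $\sqrt{tn}$ vertices with probability at most $2t+o(1)$. If it is longer, an independent walk is killed before hitting it with probability at most $\sqrt t+o(1)$. Thus $F_n$ connects all $k$ starting points except with probability $3k\sqrt t+o(1)$.

Combine this with (A.6), (A.8) and Lemma B.4. The Prokhorov distance between the conditional law of $\big(d_{\mathcal T}(U_j,U_l)/(\beta_d\sqrt N)\big)_{j,l}$ and the law of $(D_{jl})_{j,l}$ is $O(k\sqrt t)+o_{\mathbb P}(1)$. Average over the network and let $t\downarrow0$. ∎

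## B Auxiliary results

**Lemma B.1** ([10, Theorem 1.2 and Remark 1.3]). *There is $C=C(d)$ with the following property. Let $\gamma$ be a measure on $\mathbb R^d\times\mathbb R^d$ with cyclically monotone support, first marginal $\mu$ and second marginal Lebesgue measure. Let $W_R$ be the quadratic Wasserstein distance between $\mu|_{B_R}$ and the uniform measure on $B_R$ of the same mass. Let $\bar R\ge C\underline R$ and $\beta(R)=\underline R^{3/2}R^{1/2}$. Suppose that*
$$\int_{(B_{\bar R}\times\mathbb R^d)\cup(\mathbb R^d\times B_{\bar R})}|x-v|^2\,d\gamma(v,x)\le|B_{\bar R}|\,\beta(\bar R),$$
*and that $W_R^2\le|B_R|\,\beta(R)$ for all $R=2^{-j}\bar R\ge\underline R$, $j\geq0$. Then for each $R\in[C\underline R,\bar R/C]$ there is $h$ such that*
$$|x-v-h|\le CR\big(\beta(R)/R^2\big)^{1/(d+2)}$$
*for all $(v,x)$ in the support of $\gamma$ with $|v|<R$ or $|x-h|<R$.*

**Lemma B.2** ([15, 16]). *The following hold on finite connected networks.*

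*(a) (Wilson's algorithm.) The weighted spanning tree can be generated from any root by successively attaching the loop erasures of walks, each run until it hits the tree built so far.*

*(b) If $G$ is a connected subnetwork of $G'$, the weighted spanning tree of $G$ stochastically dominates the restriction to $G$ of the weighted spanning tree of $G'$.*

*(c) For a walk with a fixed number of steps, forward and backward loop erasure have the same law.*

*(d) Given its initial segment, a loop-erased walk to $\partial$ chooses its next vertex $w$ with probability proportional to the conductance to $w$ times the probability that a walk from $w$ reaches $\partial$ before that segment.*

**Lemma B.3** ([3]). *Let $(I_\alpha)$ be indicators such that each $I_\alpha$ is independent of the family indexed outside a set $\mathcal N_\alpha\ni\alpha$. The total variation distance to independent indicators with the same means is at most an absolute constant times*
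$$\sum_\alpha\sum_{\alpha'\in\mathcal N_\alpha}\mathbb EI_\alpha\,\mathbb EI_{\alpha'}+\sum_\alpha\sum_{\alpha'\in\mathcal N_\alpha\setminus\{\alpha\}}\mathbb E[I_\alpha I_{\alpha'}].$$

**Lemma B.4** ([1]). *In the uniform spanning tree of $K_n$, the distances between $k$ independent uniform vertices, divided by $\sqrt n$, converge jointly in distribution to $(D_{jl})_{j,l\le k}$. Moreover $\mathbb P(D_{12}>x)=e^{-x^2/2}$ for $x\ge0$.*
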